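# Boundedly many random elements make every finite simple group an expander

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are absolute constants $k$ and $\varepsilon>0$ such that $k$ random elements of a nonabelian finite simple group $G$ define a Cayley graph with spectral gap at least $\varepsilon$, with probability tending to $1$ as $|G|\to\infty$. This was known only for groups of Lie type of bounded rank. In particular, random Cayley graphs of $\mathrm{Alt}(n)$ of a fixed large degree are expanders, with diameter and mixing time $O(n\log n)$.

## 1. Introduction

Nikolov [N] proved that every classical group is a product of boundedly many conjugates of a subgroup of type $A$. This was an ingredient in the theorem that the finite simple groups form a family of expanders with respect to *suitably chosen* generators [KLN, K, BGT]. Lubotzky [Lu, Problem 2.28] asked whether *random* pairs of generators also work. In unbounded rank this has been open for every fixed number of generators (see [C, EJ]). To my knowledge, the best previous results are these.

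* In any finite group, $O(\log|G|)$ random elements give an expander (Alon–Roichman [AR]). For $\mathrm{Alt}(n)$ this means $O(n\log n)$ generators.
* In groups of Lie type, two random elements give a gap that depends on the rank (Bourgain–Gamburd [BG], Breuillard–Green–Guralnick–Tao [BGGT]; see also [BB]).
* Boundedly many random permutations expand on $t$-tuples for fixed $t$ [FJRST], and for $t$ up to a small power of $n$ (Cassidy [C]).
* The diameter of $\mathrm{Alt}(n)$ is at most $n^2(\log n)^{O(1)}$ for two random generators [HSZ], and $O(n^2\log n)$ for three. For classical groups with $q^{C}$ random generators it is at most $q^2n^{O(1)}$. The last two results are due to Eberhard and Jezernik [EJ].

**Theorem 1.** *There are absolute constants $k\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $G$ be a nonabelian finite simple group, and let $x_1,\dots,x_k\in G$ be independent and uniform. With probability tending to $1$ as $|G|\to\infty$, every nontrivial irreducible unitary representation $\rho$ of $G$ satisfies*
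$$\Big\|\frac1{2k}\sum_{i=1}^k\big(\rho(x_i)+\rho(x_i)^{-1}\big)\Big\|\le1-\varepsilon .$$

**Corollary 2.** *With probability tending to $1$, this Cayley graph has diameter and mixing time $O(\log|G|)$, with an absolute implied constant.*

Thus Babai's diameter conjecture holds for $k$ random generators, with the optimal order of magnitude. Our $k$ is large, and the case $k=2$ is not settled here.

**Idea of the proof.** It suffices to show that, in each irreducible representation of dimension $d$, the almost invariant vectors occupy at most $d^{1-c}$ dimensions. The main new step compares two correlated copies of the random generators, which differ by an element $\sigma$ of small support. If both copies have many almost invariant vectors, then so does their tensor product. But the two values of a word differ by a *product of conjugates of $\sigma$*, and such products can be analysed even for very long words. Hence at most one copy is bad. Varying $\sigma$ shows that bad generators are rare.

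Random conjugates were used to obtain growth in the proof of the Liebeck–Nikolov–Shalev conjecture [GLPS, Li], which suggested this approach.

## 2. Notation and quoted results

Until Section 7, $G$ is either $\mathrm{Alt}(n)$ or one of the classical groups $\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$, $\Omega(V)$ on $V=\mathbb F_q^n$. Here $q$ is a square for $\mathrm{SU}$, and $q$ is odd for $\Omega$ when $n$ is odd. Let $I$ be $\mathrm{Sym}(n)$ in the alternating case. Otherwise let $I$ be the full isometry group ($\mathrm{GL}(V)$ for $\mathrm{SL}$), so that $[I:G]\le4q$. We write $a^g=g^{-1}ag$.

Constants do not depend on $G$, and $n$ is always large in terms of the constants. "Whp" means with probability tending to $1$ as $|G|\to\infty$.

Let $\mathcal R$ be the set of irreducible representations of dimension greater than $1$ of $\mathrm{Sym}(n)$, respectively of the classical group $G$. We write $d=\dim\rho$, let $\tau$ denote the normalized trace, and put $\tau_\rho(g)=\tau(\rho(g))$. For a matrix $g$ put
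$$\operatorname{supp}g=\min_{\lambda\in\mathbb F_q}\operatorname{rank}(g-\lambda).$$
This is subadditive under products, invariant under inversion, and within a factor $2$ of the usual support over $\overline{\mathbb F}_q$.

We use the following results.

* **(F1)** For fixed $c>0$ and large $n$, $\sum_{\rho\in\mathcal R}d^{-c}\to0$ as $|G|\to\infty$ [LS1, LS2]. Also $d\ge n-1$ for $\mathrm{Sym}(n)$, and $d\ge q^{n/3}$ for classical groups [LaSe].
* **(F2)** If $g\in\mathrm{Sym}(n)$ has at most $n^\beta$ fixed points, $\beta\ge0$, then $|\chi(g)|\le\chi(1)^{(1+\beta)/2+o(1)}$ uniformly over irreducible characters $\chi$ [LaSh].
* **(F3)** For classical $G$, $|\tau_\rho(g)|\le d^{-c\operatorname{supp}(g)/n}$ with an absolute $c>0$ [LT, Theorem A and §§5–6].
* **(F4)** If $D\le V$ has dimension $j\le(n-3)/2$, the orbits on $V\setminus D$ of the pointwise stabilizer of $D$ in $I$ have size at least $q^{n-j-2}$ [LT, Lemma 2.4].
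* **(F5)** Modulo its centre, a classical $G$ in characteristic $p$ is a product of $25$ Sylow $p$-subgroups [LP].

A classical $G$ contains a subgroup $S_1\cong\mathrm{SL}(U)$ with $\dim U\ge n/2-1$, as in [N]. As an $S_1$-module, $V$ is the direct sum of $U$, at most one (conjugate) dual of $U$, and a trivial module.

For a tuple $x=(x_1,\dots,x_k)$ define elements of the group algebra
$$\Delta_x=\sum_i(2-x_i-x_i^{-1}),\qquad\mu_x^L=e^{-L\Delta_x}.$$
Then $\langle\Delta_xv,v\rangle=\sum_i\|x_iv-v\|^2$. The symmetric probability measure $\mu_x^L$ is the law of the continuous-time random walk at time $L$. Let $\nu_\rho(x;\varepsilon)$ be the proportion of eigenvalues of $\rho(\Delta_x)$ in $[0,\varepsilon]$.

A family $\mathcal S\subseteq\mathcal R$, depending on $G$, is **gapped** if there are constants $k,\varepsilon>0$ such that whp a random $k$-tuple $x$ satisfies $\rho(\Delta_x)\ge\varepsilon$ for all $\rho\in\mathcal S$. Adding generators increases $\Delta_x$, so a union of boundedly many gapped families is gapped. Our goal is to show that $\mathcal R$ is gapped.

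If $X$ is a transitive $G$-set and $\Delta_x\ge\varepsilon$ on the functions of mean zero, then
$$\big|\mu_x^L\{a:a\xi=\omega\}-|X|^{-1}\big|\le e^{-\varepsilon L}\qquad(\xi,\omega\in X).\tag{1}$$
We write $X_t$ for the set of $t$-tuples of distinct elements of $\{1,\dots,n\}$.

## 3. Spectral tools

The first lemma uses the Ahlswede–Winter method [AW], as in the proof of the Alon–Roichman theorem in [LR].

**Lemma 3.** *Let $k,\varepsilon,c>0$ be constants. Suppose that whp a random $k$-tuple $x$ satisfies $\nu_\rho(x;\varepsilon)\le d^{-c}$ for all $\rho\in\mathcal S$. Then $\mathcal S$ is gapped.*

*Proof.* Let $\Pi(x)$ be the spectral projection of $\rho(\Delta_x)$ for $[0,\varepsilon]$ if its rank is at most $d^{1-c}$, and $0$ otherwise. The law of $x$ is conjugation invariant, so by Schur's lemma $\mathbb E\Pi$ is a scalar, at most $d^{-c}$. With $e^s=d^c$ we get $\mathbb Ee^{s\Pi}\le2$.

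Take $r=\lceil4/c\rceil$ independent tuples, with projections $\Pi_1,\dots,\Pi_r$. Iterating the Golden–Thompson inequality gives $\mathbb E\operatorname{tr}e^{s\sum\Pi_j}\le2^rd$. Hence
$$\mathbb P\Big(\Big\|\sum\Pi_j\Big\|\ge r/2\Big)\le2^rd^{1-cr/2}\le2^r/d .$$
By (F1), whp this event fails for all $\rho\in\mathcal S$. So whp the concatenated tuple satisfies $\rho(\Delta)\ge\varepsilon\sum(1-\Pi_j)\ge\varepsilon r/2$ for all $\rho\in\mathcal S$. ∎

The next lemma lets us use alternating products from which degenerate elements have been discarded. It rests on an identity of Ihara–Bass type.

**Lemma 4.** *Let $D_1,D_2$ be positive semidefinite $d\times d$ matrices, let $H\ge12$, and let $\varepsilon,L>0$ satisfy $\varepsilon L\le H/64$. Let $R,S$ be Hermitian contractions within $e^{-H}$ in operator norm of $e^{-LD_1}$ and $e^{-LD_2}$, respectively. For even $m\ge2$, the proportion of eigenvalues of $D_1+D_2$ in $[0,\varepsilon]$ is at most*
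$$e^{mH/2}\,|\tau((RS)^m)|+e^{-mH/2}.$$

*Proof.* Put $\kappa=e^{-H}$ and $z=\kappa^{-1/4}$. Let $W$ be the spectral subspace in question. For $0\le y\le z$ define the Hermitian matrix
$$M(y)=(1+yR)^{-1}+(1+yS)^{-1}-1.$$
It satisfies $(1+yR)M(y)(1+yS)=1-y^2RS$.

A unit vector $v\in W$ has spectral mass at most $1/8$ where $D_1>8\varepsilon$. Since $1+zR\ge\frac12+ze^{-LD_1}$,
$$\langle(1+zR)^{-1}v,v\rangle\le\tfrac14+e^{8\varepsilon L}/z\le\tfrac14+e^{-H/8}<\tfrac12 .$$
The same holds for $S$, so $M(z)$ is negative definite on $W$. As $M(0)=1$, continuity of the ordered eigenvalues gives $\sum_{0<y<z}\dim\ker M(y)\ge\dim W$. Thus $RS$ has at least $\dim W$ real eigenvalues exceeding $\kappa^{1/2}$.

Suppose $RSu=\zeta u$ with $u\ne0$ and $\zeta\notin\mathbb R$, and put $v=Su$. Then $\langle Rv,v\rangle=\zeta\langle u,Su\rangle$, so both inner products vanish. From $(1-S)(S+\kappa)\ge0$ we get $\|v\|^2\le\kappa\|u\|^2$. Likewise $\|Rv\|^2\le\kappa\|v\|^2$, and so $|\zeta|\le\kappa$.

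Since $m$ is even, it follows that $\operatorname{Re}\operatorname{tr}(RS)^m\ge\kappa^{m/2}\dim W-\kappa^md$. ∎

**Proposition 5.** *Let $B\subset G$ be closed under inversion and under conjugation by $I$. Suppose that a random tuple $x$ of constant length whp satisfies $\mu_x^L(B)\le e^{-H}$, where $H\ge12$ and $L=O(H)$. Let $\eta>0$ be a constant. Suppose that every $\rho\in\mathcal S$ satisfies $\eta\log d\ge4H$ and*
$$\mathbb E_{g\in I}\,|\tau_\rho(a_1b_1^g\cdots a_mb_m^g)|\le d^{-\eta}\tag{2}$$
*whenever $1\le m\le\eta\log d/H$ and $a_i,b_i\in G\setminus B$. Then $\mathcal S$ is gapped.*

*Proof.* Let $x,y$ be independent tuples, and let $\mathcal E$ be the event that both satisfy the hypothesis. On $\mathcal E$, Lemma 4 applies, with a small constant $\varepsilon$, to
$$R=\sum_{a\notin B}\mu_x^L(a)\rho(a),\qquad S=\sum_{b\notin B}\mu_y^L(b)\rho(b).$$
Take the largest even $m\le\eta\log d/H$. Replacing $y$ by $y^g$ preserves its law and the event $\mathcal E$, so $\mathbb E[1_{\mathcal E}|\tau((RS)^m)|]\le d^{-\eta}$. Hence $\mathbb E[1_{\mathcal E}\,\nu_\rho(x,y;\varepsilon)]\le2d^{-\eta/4}$. By Markov's inequality and (F1), whp $\nu_\rho(x,y;\varepsilon)\le d^{-\eta/8}$ for all $\rho\in\mathcal S$. Apply Lemma 3. ∎

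## 4. Representations of small dimension

Consider a word with constants
$$w(g)=c_mg^{e_m}\cdots c_1g^{e_1}c_0,\qquad m\ge1,\quad e_i=\pm1,\quad c_i\in G.$$
Following [ST], call $c_i$ *critical* if $0<i<m$ and $e_{i+1}=-e_i$. The next lemma uses the exposure method of [BS, FJRST, EJ].

**Lemma 6.** *Let $g\in I$ be uniform.*

*(a) Let $I=\mathrm{Sym}(n)$. If each critical constant has at most $f$ fixed points and $mT\le n/2$, then*
$$\mathbb E\,(\operatorname{fix}w(g)/n)^T\le\big(4m(f+mT)/n\big)^T .$$

*(b) Let $G$ be classical and fix $0<\theta\le1$. If each critical constant has support at least $\theta n$ and $m\le\theta n/8$, then $\mathbb P(\operatorname{supp}w(g)<\theta n/4)\le q^{-\theta n/4}$.*

*Proof.* We evaluate $w(g)$ letter by letter, revealing values of $g^{\pm1}$ as needed. A query is *free* if its argument is not in the known domain of that letter. In (b) the known domain is taken to be a linear subspace.

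(a) Follow $T$ independent uniform points in turn, and condition on the earlier trajectories. The first query is free except with probability at most $mT/n$. The answer $y$ to a free query is uniform on at least $n/2$ points. The next query is then free unless $c_iy$ lies in a previously determined set of at most $mT$ points, or $c_i$ is critical and fixes $y$. If the last query is free, the trajectory closes with probability at most $2/n$. So each trajectory closes with conditional probability at most $4m(f+mT)/n$.

(b) Follow one uniform vector $v$. The first query is free unless $v=0$. By (F4), the answer $y$ to a free query is uniform on at least $q^{n-m-2}$ vectors. There is a previously determined subspace $D$ of dimension at most $m$ such that the next query is free unless $c_iy\in D$, or $c_i$ is critical and $c_iy\in D+\langle y\rangle$. This excludes at most $q^{1+m+n-\theta n}$ values of $y$. At the last query, at most $q$ values give $w(g)v\in\langle v\rangle$. Hence
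$$\mathbb P(w(g)v\in\langle v\rangle)\le q^{-n}+mq^{2m+3-\theta n}\le q^{-\theta n/2}.$$
If $\operatorname{supp}w(g)<\theta n/4$, this event has conditional probability at least $q^{-\theta n/4}$. ∎

**Lemma 7.** *In the alternating case put $L=\log n$ and $B=\{g:\operatorname{fix}g>\sqrt n\}$. In the classical case put $L=\log(nq)$ and $B=\{g:\operatorname{supp}g<n/16\}$. There is $c>0$ such that whp a random pair $x$ satisfies $\mu_x^L(B)\le e^{-cL}$.*

*Proof.* The walk makes more than $20L$ jumps with probability at most $e^{-L}$. By Kesten's theorem, its word is trivial in the free group with probability at most $e^{-(4-2\sqrt3)L}$. By Markov's inequality, it therefore suffices to show that $\mathbb P(w(x_1,x_2)\in B)\le e^{-c'L}$ for each nontrivial reduced word $w$ of length at most $20L$.

Suppose first that $G$ is alternating or $q\le n^{20}$, so that $L=O(\log n)$. Apply Lemma 6 to the words $x_1^j$ with $0<|j|\le20L$, taking $T=1$ or $\theta=1$. Passing from $I$ to $G$ costs a factor $[I:G]$. Except with probability $n^{-c''}$, all these powers have at most $n^{1/8}$ fixed points, respectively support at least $n/4$. This settles the case where $w$ is a power of $x_1$. Otherwise $w$ is a word in $x_2$ whose critical constants are such powers, and Lemma 6 with $T=1$ or $\theta=1/4$ gives the claim.

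Now let $q>n^{20}$. The group $\mathrm{SL}_2(\mathbb F_p[t])$ contains a free pair with entries of degree at most $8$. Indeed, by ping-pong the upper and lower unipotent matrices $u(f),l(f)$ with $f\in t\mathbb F_p[t]$ generate a free product, so we may take $[u(t),l(t)]$ and $[u(t^2),l(t^2)]$. On this pair $w$ is nonscalar, of degree at most $160L<q$. Specializing $t$, we see that $w$ takes a nonscalar value in $\mathrm{SL}_2(q)$.

Embed $\mathrm{SL}_2(q)$ in $S_1$ with $\lfloor\dim U/2\rfloor$ equal diagonal blocks. We obtain a value $g_0$ of $w$ on $G$ and a block diagonal matrix $J$ with $\operatorname{rank}(g_0J-Jg_0)\ge n/8$. Let $F(g)$ be a minor of $gJ-Jg$ of order $\lceil n/8\rceil$ with $F(g_0)\ne0$. Since $\operatorname{rank}(gJ-Jg)\le2\operatorname{supp}g$, the polynomial $F$ vanishes on $B$.

Let $q_0=\sqrt q$ in the unitary case, and $q_0=q$ otherwise. A Sylow $p$-subgroup is a product of $O(n^2)$ root subgroups, each parametrized by polynomials of bounded degree in variables from $\mathbb F_{q_0}$. By (F5) there is a map $\Phi:\mathbb F_{q_0}^N\to G$, onto modulo scalars, such that the entries of $\Phi^{\pm1}$ are polynomials of degree $O(n^2)$.

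For any $y_1,y_2\in G$, the polynomial $F(w(y_1\Phi(t_1),y_2\Phi(t_2)))$ is nonzero and has degree $O(n^3L)$. Apply the Schwartz–Zippel lemma and average over $y_1,y_2$. This gives $\mathbb P(w(x)\in B)=O(n^3L/\sqrt q)\le q^{-1/4}$. ∎

**Proposition 8.** *(a) For classical $G$, the family $\{\rho\in\mathcal R:d\le q^n\}$ is gapped.*

*(b) For alternating $G$ and fixed $0<\gamma<1/2$, the family $\{\rho\in\mathcal R:\log d\le n^{1-\gamma}\}$ is gapped.*

*Proof.* (a) Use Proposition 5 with $B$, $L$ and $H=cL$ from Lemma 7. If $\eta$ is small, then $m\le n/256$ in (2). By Lemma 6(b) with $\theta=1/16$, the word in (2) has support at least $n/64$ except with probability $q^{-n/64}\le d^{-1/64}$. Now (F3) gives (2) for small $\eta$. The condition $\eta\log d\ge4H$ follows from (F1).

(b) Put $B=\{g:\operatorname{fix}g>n^{1-\gamma}\}$ and $\eta=\gamma/20$. Suppose that whp $\mu_x^L(B)\le e^{-H}$, with $H\ge12$ and $L=O(H)$. We claim that the representations with
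$$4H/\eta\le\log d\le\min(Hn^{\gamma/4},\,n^{1-\gamma})\tag{3}$$
are gapped. Indeed, $m\le n^{\gamma/4}$ in (2). Lemma 6(a) with $T=\lceil\log d\rceil$ shows that the word in (2) has more than $n^{1-\gamma/4}$ fixed points with probability at most $(O(n^{-\gamma/4}))^T\le1/d$. So (F2) gives (2), and Proposition 5 proves the claim.

Lemma 7 allows $H=c\log n$ for any small $c>0$. Thus $\{\log d\le n^{\gamma/4}\}$ is gapped.

Suppose that $\{\log d\le n^\alpha\}$ is gapped, with $\alpha\le1-\gamma$, and put $u=\lfloor n^\alpha/\log n\rfloor$. By (1), whp the walk on $X_u$ is within a factor $2$ of uniform at some time $L=O(n^\alpha)$. Then
$$\mu_x^L(B)\le2\binom nu\Big/|X_u|=2/u!\le e^{-cn^\alpha}$$
for any small $c>0$. By (3) we may replace $\alpha$ by $\min(\alpha+\gamma/5,1-\gamma)$. Boundedly many such steps finish the proof. ∎

## 5. Classical groups

**Proposition 9.** *For classical $G$, the family $\mathcal R$ is gapped.*

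*Proof.* By (F4), the orbits of $G$ on the nonzero vectors of $V$ and $V^*$ have size at least $q^{n/2}$. Let $x,y$ be independent random tuples of a large constant length. By Proposition 8(a) and (1), there is $L=O(n\log q)$ such that whp
$$\mu_x^L\{a:av=v'\},\ \ \mu_y^L\{a:av=v'\}\ \le\ 2q^{-n/2}\tag{4}$$
for all nonzero $v,v'$ in $V$, and likewise in $V^*$. Fix such $x,y$. Note that (4) survives conjugating $y$.

For each power of two $j\le n$, put
$$\mathcal R_j=\{\rho:q^{jn}<d\le q^{2jn}\},\qquad m=2\lceil j/1000\rceil,\qquad\ell=\lfloor n/(40m)\rfloor.$$
Then $j/500\le m\le2j$ and $n/80\le m\ell\le n/40$.

There is a subgroup $K\le S_1$ with $|K|\ge q^{n/4}$ such that every $\sigma\in K\setminus\{1\}$ has $\ell\le\operatorname{rank}(\sigma-1)\le2\ell$ on $V$. To construct it, write $U=U_1\oplus U_2$ with $\dim U_1=\ell$. Identify $U_2$ with an extension field of $\mathbb F_q$ and choose a linear injection $\iota:U_1\to U_2$. Let $K$ consist of the maps $(u_1,u_2)\mapsto(u_1,u_2+\lambda\iota(u_1))$ with $\lambda\in U_2$.

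**Claim.** *There are constants $\varepsilon,c>0$ such that, for all $x,y$ satisfying (4), all $\sigma\in K\setminus\{1\}$ and all $\rho,\rho'\in\mathcal R_j$,*
$$\nu_\rho(x,y;\varepsilon)\,\nu_{\rho'}(x,y^\sigma;\varepsilon)\le q^{-2cjn}.$$

Let $a_1,\dots,a_{2m}$ be independent, with laws alternately $\mu_x^L$ and $\mu_y^L$. Put
$$w=a_1a_2\cdots a_{2m},\qquad w'=a_1a_2^\sigma a_3a_4^\sigma\cdots a_{2m-1}a_{2m}^\sigma .$$
With $p_i=a_1\cdots a_i$ and $\sigma_i=p_i\sigma^{(-1)^i}p_i^{-1}$, we have $w'w^{-1}=\sigma_1\cdots\sigma_{2m}$.

Let $z_i=\sigma_1\cdots\sigma_i$ and $\ell'=\operatorname{rank}(\sigma-1)$. The identity
$$z_i-1=\big((z_{i-1}-1)-(\sigma_i^{-1}-1)\big)\sigma_i$$
shows that $\operatorname{rank}(z_i-1)$ changes by at most $\ell'$ at each step. It increases by $\ell'$ if the column spaces of $z_{i-1}-1$ and $\sigma_i^{-1}-1$ meet trivially and so do their row spaces. By (4) and a union bound over pairs of vectors, this condition fails with probability at most $4q^{2m\ell'-n/2}\le q^{-n/3}$, given $a_1,\dots,a_{i-1}$.

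So, except with probability at most $4^mq^{-mn/6}$, fewer than $m/2$ steps fail. In that case
$$n/80\le m\ell'\le\operatorname{rank}(w'w^{-1}-1)\le n/10 .$$
Then $\operatorname{supp}(w'w^{-1})\ge n/80$, so $w$ or $w'$ has support at least $n/160$. By (F3), there is a constant $c_1>0$ with
$$\mathbb E\,|\tau_\rho(w)\tau_{\rho'}(w')|\le q^{-c_1jn}.\tag{5}$$

In the representation $\rho\otimes\rho'$ of $G\times G$, let $D_1$ and $D_2$ be the Laplacians of the tuples $((x_i,x_i))_i$ and $((y_i,y_i^\sigma))_i$. The triangle inequality gives
$$D_1+D_2\le2\big(\rho(\Delta_{x,y})\otimes1+1\otimes\rho'(\Delta_{x,y^\sigma})\big).$$
Thus the product in the Claim is at most the proportion of eigenvalues of $D_1+D_2$ in $[0,4\varepsilon]$.

Apply Lemma 4 with $R=e^{-LD_1}$, $S=e^{-LD_2}$, $H=\frac12c_1n\log q$ and $4\varepsilon L\le H/64$. By (5), this proportion is at most $q^{-c_1jn/2}+q^{-c_1mn/4}$. This proves the Claim.

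Call $g\in G$ *bad* if $\nu_\rho(x,y^g;\varepsilon)>q^{-cjn}$ for some $\rho\in\mathcal R_j$. By the Claim, each coset $gK$ contains at most one bad element. So a random $g$ is bad with probability at most $q^{-n/4}$. Sum over the $O(\log n)$ values of $j$, and recall that for random $y$ the tuple $y^g$ has the same law as $y$. We find that whp $\nu_\rho(x,y;\varepsilon)\le d^{-c/2}$ whenever $d>q^n$. Lemma 3 and Proposition 8(a) finish the proof. ∎

## 6. Alternating groups

For $\mathrm{Alt}(n)$, support of linear size does not force a power saving in character values. We therefore work with the expansion of small subsets of $X_t$.

### 6.1. Almost invariant sets

Let a tuple $x$ act on a finite set $X$. A nonempty set $\Omega\subseteq X$ is **$\varepsilon$-closed** if
$$\langle\Delta_x1_\Omega,1_\Omega\rangle=\sum_i|x_i\Omega\,\triangle\,\Omega|\le\varepsilon|\Omega|.$$
Consider the following statement.

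> $P(\alpha)$: There are constants $k,\varepsilon,c,A>0$ such that whp a random $k$-tuple has the following property. For every power of two $t=\delta n$ with $An^{0.99}\le t\le n/A$, every $\varepsilon$-closed subset of $X_t$ has more than $\exp(c\,\delta^\alpha n\log n)$ elements.

The property is preserved by adding generators. We prove $P(2)$ by comparing two copies, and then improve it to $P(1)$. The next lemma is standard (compare [GMT]).

**Lemma 10.** *If every $\varepsilon$-closed set for the $k$-tuple $x$ has more than $M$ elements, then $\mu_x^L\{a:a\xi=\omega\}\le2/M+e^{-\lambda L}$ for all $\xi,\omega\in X$, where $\lambda=\varepsilon^2/(4k)$.*

*Proof.* Suppose $f\ge0$ is supported on at most $M$ points. Summing over the level sets of $f^2$ and using Cauchy–Schwarz,
$$\varepsilon\|f\|^2\le\sum_{i,\xi}|f(x_i\xi)^2-f(\xi)^2|\le2\sqrt k\,\|f\|\,\langle\Delta_xf,f\rangle^{1/2}.$$
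For a probability vector $p$, apply this to $f=(p-1/M)_+$. This gives $\langle\Delta_xp,p\rangle\ge\lambda(\|p\|^2-2/M)$. Integrating in $L$, we obtain $\|e^{-L\Delta_x/2}1_\xi\|^2\le2/M+e^{-\lambda L}$. Cauchy–Schwarz finishes the proof. ∎

Put $r=\lfloor n^{0.8}\rfloor$. By Proposition 8(b) and (1), there are constants $C_1,C_2$ such that a random tuple $x$ of large constant length whp satisfies the following.

* **(D1)** At time $L_1=C_1\log n$, the transition probabilities on $X_4$ are within $n^{-100}$ of uniform.
* **(D2)** At time $C_2r\log n$, the transition probabilities on $X_r$ are at most $2/|X_r|$.

We assume (D1) and (D2) from now on.

A *statistic* is a function $F(a)$ on $\mathrm{Sym}(n)$ that is a sum of $O(n^4)$ indicators of events $\{ay=y',\,az=z'\}$ and changes by $O(1)$ when two values of $a$ are exchanged. Let $\overline F$ be its mean under the uniform measure. Its variance under that measure is $O(n)$, by the martingale that reveals one value of $a$ at a time. By (D1), its mean and variance under $\mu_x^{L_1}$ differ from these by $o(1)$. Hence
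$$\mu_x^{L_1}\{|F-\overline F|>n^{3/4}\}=O(n^{-1/2}).\tag{6}$$

Let $X$ be a finite $G$-set. Call $\mathcal T\subseteq X$ **typical for $\xi$** if $\mu_x^{L_1}\{a:a\omega\notin\mathcal T\}\le n^{-1/3}$ for all $\omega\in G\xi$. Each typical set below is defined by boundedly many statistics, and is typical by (6).

**Lemma 11.** *For each constant $0<\theta\le1/(4C_1)$ there is $\varepsilon>0$ with the following property. Let $g$ be a permutation of $X$, let $\Omega$ be $\varepsilon$-closed for $(x,g)$, and let $L\ge2L_1$. There is a nonempty $\Omega_0\subseteq\Omega$ such that, for each $\xi\in\Omega_0$:*

*(i) $g\xi$ or $g^{-1}\xi$ lies in $\Omega_0$;*

*(ii) $\mu_x^L\{a:a\xi\in\Omega_0\cap\mathcal T\}\ge\frac12e^{-\theta L}$ whenever $\mathcal T$ is typical for $\xi$.*

*Proof.* Put $L_2=L-L_1$. Delete points from $\Omega$ one at a time. A point $\xi$ may be deleted for reason $i\in\{1,2\}$ if the walk from $\xi$ lies in the current set at time $L_i$ with probability less than $e^{-\theta L_i}$. It may be deleted for reason $3$ if neither $g\xi$ nor $g^{-1}\xi$ is in the current set. Continue as long as possible, and let $B_i$ be the set deleted for reason $i$.

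We have $B_3\cap gB_3=\emptyset$, so $|B_3|\le(1+\varepsilon)|\Omega|/2$.

For $i\le2$, symmetry of the walk gives $\langle e^{-L_i\Delta_x}1_{B_i},1_{B_i}\rangle\le2e^{-\theta L_i}|B_i|$. Let $E$ be the spectral projection of $\Delta_x$ for $[0,\theta/2]$. Then
$$\|E1_{B_i}\|^2\le2e^{-\theta L_i/2}|\Omega|,\qquad\|(1-E)1_\Omega\|^2\le(2\varepsilon/\theta)|\Omega|.$$
So for small $\varepsilon$,
$$|B_i|=\langle1_{B_i},1_\Omega\rangle\le\big(2e^{-\theta L_i/4}+\sqrt{2\varepsilon/\theta}\,\big)|\Omega|\le|\Omega|/10 .$$

The remaining set $\Omega_0$ is therefore nonempty, and it satisfies (i). For (ii), run the walk for time $L_2$ and then for time $L_1$. The probability in question is at least $e^{-\theta L_2}(e^{-\theta L_1}-n^{-1/3})$, and $e^{-\theta L_1}\ge n^{-1/4}$. ∎

Lemma 11 lets us define a **guided walk** on $\Omega_0$. One step from $\xi$ is as follows.

1. Choose a set $\mathcal T$ typical for $\xi$, depending on the past.
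2. Draw $a$ from $\mu_x^L$ conditioned on $a\xi\in\Omega_0\cap\mathcal T$.
3. Move to $g^ea\xi\in\Omega_0$, where the sign $e=\pm1$ is chosen by a fixed rule.

By (ii),
$$\text{the law of }a\text{, given the past, is at most }2e^{\theta L}\mu_x^L.\tag{7}$$

### 6.2. Two copies

**Proposition 12.** *$P(2)$ holds.*

*Proof.* Fix $x$ and $t=\delta n\ge n^{0.99}$. Put
$$s=8\lceil n^{0.8}\delta^{-2}\rceil\le n^{0.83},\qquad m=\lfloor n/(4s)\rfloor,\qquad L=C_2r\log n .$$
Then $mr\ge\delta^2n/100$. Take $\theta\le1/(200C_2)$, with $\varepsilon$ from Lemma 11.

Let $g\in G$, and let $\sigma\in G$ be an involution moving $s$ points. Suppose that $\Omega,\Omega'\subseteq X_t$ are $(\varepsilon/2)$-closed for $(x,g)$ and $(x,g\sigma)$, respectively. We claim that
$$|\Omega||\Omega'|\ge2^{-m}n^{mr/400}.\tag{8}$$

The set $\Omega\times\Omega'$ is $\varepsilon$-closed for $x$, acting diagonally, together with $(g,g\sigma)$. To a state $(\xi,\xi')$ attach the partial matching
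$$Z=\{(j,j'):\xi_j=\xi'_{j'}\}.$$
The diagonal action preserves $Z$. Applying $(g,g\sigma)^e$ replaces it by $\{(j,j'):\xi_j=\sigma_e\xi'_{j'}\}$, where $\sigma_{1}=\sigma$ and $\sigma_{-1}=g\sigma g^{-1}$. Thus a pair outside $Z$ is *created* when $\{\xi_j,\xi'_{j'}\}$ is a $2$-cycle of $\sigma_e$. A pair in $Z$ is *destroyed* when $\sigma_e$ moves its common position.

We run $m$ steps of a guided walk, maintaining a set of at most $mr$ *recorded* pairs of $Z$, initially empty. After a uniformly random diagonal move, the expected number of created pairs is
$$\frac{s(t^2-|Z|)}{n(n-1)}\ge4r,$$
and the expected number of destroyed recorded pairs is at most $mrs/n\le r/4$. Both counts are statistics. By (6) we may therefore require that, for either sign, at least $r$ pairs are created and at most $r/2$ recorded pairs are destroyed. At step $i$ we record a set $A_i$ of $r$ created pairs. At the end, $Z$ contains at least $mr/2$ pairs from $\bigcup A_i$.

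Fix a partial matching $Z^*$. If the walk ends with $Z=Z^*$, then $|A_i\cap Z^*|\ge r/4$ for at least $m/4$ values of $i$.

We bound the probability of this at one step, given the past. Let $(\xi,\xi')$ be the current state, and put $r'=\lceil r/8\rceil$. Each $2$-cycle creates at most two pairs. So $a^{-1}$ must carry $r'$ of the $2$-cycles of $\sigma_e$ into the set $\{\{\xi_j,\xi'_{j'}\}:(j,j')\in Z^*\}$, which has at most $n$ elements. Sum over the two signs and the choice of cycles. By (D2), this event has $\mu_x^L$-measure at most
$$4s^{r'}\big(2n/(n-r)^2\big)^{r'}\le4(3s/n)^{r'}\le n^{-r/60}.$$
By (7), its conditional probability is at most $n^{-r/100}$.

Hence the walk ends with $Z=Z^*$ with probability at most $2^mn^{-mr/400}$. At most $|\Omega||\Omega'|$ matchings can occur, so (8) follows.

Call $g$ *bad* if $(x,g)$ has an $(\varepsilon/2)$-closed subset of $X_t$ of size at most $\exp(c\delta^2n\log n)$, where $c$ is a small constant. Choose $M\ge n^{0.1}$ involutions $\pi_1,\dots,\pi_M$ with disjoint supports of size $s/2$. They are even because $8\mid s$. Applying (8) to $g\pi_i$ and $\sigma=\pi_i\pi_j$ shows that at most one of $g\pi_1,\dots,g\pi_M$ is bad. So a random $g$ is bad with probability at most $n^{-0.1}$. Sum over the $O(\log n)$ values of $t$. ∎

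### 6.3. Gaining powers of $\delta$

**Proposition 13.** *For $\alpha\in\{2,5/3,4/3\}$, $P(\alpha)$ implies $P(\alpha-1/3)$.*

*Proof.* Fix $x$ satisfying (D1), (D2) and the property in $P(\alpha)$. Let $t=\delta n$ be a power of two in $[An^{0.99},n/A]$, with $A$ large, and put $L=\delta^\alpha n\log n$. By Lemma 10 there is a constant $0<c_0\le1$ such that
$$\mu_x^L\{a:a\xi=\omega\}\le e^{-c_0L}\qquad(\xi,\omega\in X_{t/2}).\tag{9}$$
Put
$$m=\lfloor\delta^{-1/3}\rfloor,\qquad h=mL,\qquad c_1=c_0/100,\qquad u=\lfloor c_1h/\log n\rfloor .$$
Then $u\ge c_1\delta^{5/3}n/4$. For large $A$ we thus have $2\delta^2n\le u\le t/100$ and $3mu\le n/2$. Take $\theta\le c_1/20$, with $\varepsilon$ from Lemma 11.

We show that for a random $g\in G$, whp every $\varepsilon$-closed $\Omega\subseteq X_t$ for $(x,g)$ has size at least $e^{c_1h/20}$. This gives $P(\alpha-1/3)$.

*Step 1: choosing $g$.* Consider two words with the same signs,
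$$g^{e_m}a_m\cdots g^{e_1}a_1\qquad\text{and}\qquad g^{e_m}a'_m\cdots g^{e_1}a'_1 .$$
When a word is applied to a point, each letter $g^{\pm1}$ traverses an *arc* $(v,gv)$, forwards or backwards. Call the pair of words *singular* for $g$ if there are $u$ distinct points with the following data.

* For each point, there is an initial segment (read from the right) of each word, and the two segments send the point to the same place.
* For each point, one letter $g^{\pm1}$ in its two segments is marked.
* The arc traversed at each marked letter is traversed exactly once in all $2u$ truncated trajectories together.

Fix the $a_i,a_i',e_i$, and let $g\in\mathrm{Sym}(n)$ be uniform. There are at most $\binom nu(18m^3)^u$ choices of points, segments and marks. Fix one choice.

For a point $y$, the two segments combine into a word $p'g^{\pm1}p$ that must fix $y$, where the displayed letter is the marked one. Reveal the arcs needed to compute $py$ and $p'^{-1}y$, for all $u$ points. At most $2mu$ arcs are revealed. Singularity now requires the presence of $u$ specified, distinct, unrevealed arcs. This has probability at most $(2/n)^u$.

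Since $u\ge n^{0.98}$ and $m^3\le n^{0.01}$, the pair is singular with probability at most $(100m^3/u)^u\le n^{-u/2}$. By Markov's inequality, all but a proportion $2n^{-u/4}$ of the elements $g\in G$ satisfy
$$\sum_{e_1,\dots,e_m}(\mu_x^L)^{\otimes2m}\{(a_i,a_i')_i:\text{the pair is singular for }g\}\le2^mn^{-u/4}.\tag{10}$$
So whp (10) holds for all $t$ under consideration. Fix such a $g$, and an $\varepsilon$-closed set $\Omega$.

*Step 2: a walk that rarely reuses arcs.* Regard the coordinates of a tuple as $t$ particles, and run $m$ steps of a guided walk in $\Omega$. A particle is *spoiled* if it ever traverses an arc that it has traversed before, or an arc that has already been traversed twice.

Let $Y_1$ and $Y_2$ be the sets of arcs traversed so far at least once and at least twice. By (6), we may require the following at each step, for either sign.

* For $i=1,2$, at most $\delta|Y_i|+n^{3/4}$ particles traverse an arc of $Y_i$.
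* At most $\delta m+n^{3/4}$ particles traverse one of their own earlier arcs.

Since $|Y_1|\le mt$, we get $|Y_2|\le m^2\delta t+mn^{3/4}$. The number of spoiled particles is therefore at most
$$m^3\delta^2t+4mn^{3/4}\le2\delta^2n\le u .$$

*Step 3: collisions.* Run two independent copies of this walk from the same point. By Cauchy–Schwarz, they have the same signs and the same endpoint with probability at least $2^{-m}/|\Omega|$. We bound this probability from above. A particle *splits* if its positions in the two walks ever differ.

Suppose first that at most $9u$ particles split. Condition on the first walk and fix a set of $9u$ particles containing those that split. At each step, the second walk must send the other particles, at least $t/2$ of them, to prescribed places. By (7) and (9), this case has probability at most
$$n^{9u}\,2^me^{(\theta-c_0)h}\le e^{-c_0h/2}.$$

Otherwise at least $7u$ particles split and are unspoiled in both walks. We show that the pair of words is then singular.

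Take such a particle, with arcs $v_1,\dots,v_m$ in the first walk and $v_1',\dots,v_m'$ in the second. Neither list has a repetition. Let $i$ be minimal with $v_i\ne v_i'$.

* If $v_i$ is not in the second list, take the full words and mark $v_i$.
* Otherwise $v_i=v'_j$ for some $j>i$. Stop the first word just before $v_i$ is traversed. Stop the second at the same point, just before or just after $v_j'$ is traversed. Mark $v_i'$.

In both cases the marked arc occurs exactly once in the particle's two truncated trajectories.

In each walk, an arc is traversed at most twice by unspoiled particles. So each marked arc is used by at most three other particles among our $7u$. Join two of these particles if one uses the marked arc of the other. Every subgraph of this graph has average degree at most $6$, so the graph is $7$-colourable. An independent set of size $u$ witnesses singularity.

By (7) and (10), this second case has probability at most $8^me^{2\theta h}n^{-u/4}\le e^{-c_1h/10}$. Altogether,
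$$2^{-m}/|\Omega|\le2e^{-c_1h/10}.$$
Since $m=o(h)$, this gives $|\Omega|\ge e^{c_1h/20}$. ∎

### 6.4. From tuples to representations

**Proposition 14.** *For alternating $G$, the family $\mathcal R$ is gapped.*

*Proof.* By Propositions 12 and 13, $P(1)$ holds, with some constant $A$. By Lemma 10 there is a constant $0<c\le1/100$ such that whp, for every $t$ in the range of $P(1)$ and with $h=t\log n$,
$$\mu_x^h\{a:a\xi=\xi\}\le n^{-ct}\qquad(\xi\in X_t).$$
If also $t\ge n^{1-c/3}$, then
$$\mu_x^h\{a:\operatorname{fix}a\ge t\}\le\binom ntn^{-ct}\le n^{-ct/2}.\tag{11}$$

By Proposition 8(b), it suffices to treat $\rho$ with $\log d>n^{1-c/4}$. Put $\eta=\min(1/A,1/10)$, and choose a power of two $t$ with $d^{\eta/2}\le n^t\le d^\eta$. Then $n^{1-c/3}\le t\le\eta n$, so (11) applies.

Suppose that $a$ has $f<t$ fixed points. Then it is a fixed-point-free element of a subgroup $\mathrm{Sym}(n-f)$ of index at most $n^f$. By Frobenius reciprocity, the restriction of $\rho$ to this subgroup has at most $n^f$ irreducible constituents, counted with multiplicity. So (F2) gives
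$$|\tau_\rho(a)|\le n^td^{-1/2+o(1)}\le d^{-1/3}.$$
Together with (11), this yields
$$\nu_\rho(x;c/8)\le e^{ch/8}\,\tau\big(\rho(\mu_x^h)\big)\le d^{c\eta/8}\big(d^{-c\eta/4}+d^{-1/3}\big)\le d^{-c\eta/10}.$$
Lemma 3 finishes the proof. ∎

## 7. Proof of Theorem 1

Every nontrivial irreducible representation of $\mathrm{Alt}(n)$ occurs in the restriction of a member of $\mathcal R$. Every nontrivial irreducible representation of a simple classical group lifts to a member of $\mathcal R$. By Propositions 9 and 14, there are thus constants $n_0,k_0,\varepsilon_0>0$ such that, for these simple groups with $n\ge n_0$, whp
$$\sum_{i\le k_0}\|x_iv-v\|^2\ge\varepsilon_0\|v\|^2$$
in every nontrivial irreducible representation.

The elements $x_{2i-1}x_{2i}$ are also independent and uniform. Hence whp
$$\sum_{i\le2k_0}\|x_iv+v\|^2\ge\frac12\sum_{i\le k_0}\|x_{2i-1}x_{2i}v-v\|^2\ge\frac{\varepsilon_0}2\|v\|^2 .$$
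For $k=2k_0$, these two inequalities bound the spectrum of the operator in Theorem 1 away from $1$ and from $-1$.

By the classification of finite simple groups, all but finitely many of the remaining groups are of Lie type and of rank bounded in terms of $n_0$. For these, the main theorem of [BGGT] gives a two-sided gap depending only on the rank for a random pair, with probability tending to $1$. Passing from two generators to $k$ multiplies the gap by at least $2/k$. This proves Theorem 1. ∎

Corollary 2 follows because the distribution of the walk after $N$ steps is within $(1-\varepsilon)^N$ of uniform at every point.
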